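\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sch}{\mathfrak S}
\newtheorem{thm}{Theorem}

\begin{document}

\title{On Hamiltonian-Equivariant Quantum Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Take a complete flag in $\CC^n$ and let one of its subspaces move between its two neighbours. The flag sweeps out a line, and every line through the given flag is one of these $n-1$. In dimension four, counts of this kind govern the whole group of symplectomorphisms: Gromov \cite{Gr} deduced from them that the Hamiltonian groups of $\CC P^2$ and of the monotone $S^2\times S^2$ retract onto $PU(3)$ and $SO(3)\times SO(3)$. In higher dimensions his argument breaks down, because the curves no longer persist when the almost complex structure is changed. Only their algebraic number does.

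Givental--Kim \cite{GK}, Astashkevich--Sadov \cite{AS} and Kim \cite{K1} organized the algebraic numbers of spheres in the fibers of a fibration into the {\em vertical quantum cohomology} of the total space. For bundles of flag manifolds associated with a compact Lie group they computed it, and for complete flags the answer is the Toda lattice \cite{GK,K1,K2}. The natural structure group for counting spheres is, however, the infinite-dimensional group of all Hamiltonian diffeomorphisms. Its classifying space is not understood, so for a general Hamiltonian fibration one has first to find the ordinary cohomology ring.

\bigskip

We determine both rings for all Hamiltonian fibrations with a monotone complete flag manifold as the fiber. They turn out to be the rings of linear flag bundles.

\bigskip

Let $G$ be a compact simply connected Lie group with maximal torus $T$ and Weyl group $W$. Give $X=G/T$ an invariant complex structure and the invariant K\"ahler form $\omega$ with $[\omega]=c_1(X)$. Let $\Ham$ be the identity component of the group of symplectomorphisms of $(X,\omega)$. A {\em Hamiltonian fibration} is a bundle $\pi:E\to B$ over a connected CW complex with fiber $X$ and structure group $\Ham$. Cohomology is rational unless we say otherwise. Recall that $H^*(BG)=H^*(BT)^W$, and that Borel's map $H^*(BT)\to H^*(X)$ is the quotient by the invariants of positive degree.

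\begin{thm}\label{classical}
For every Hamiltonian fibration there is a unique graded ring homomorphism $\varphi:H^*(BT)\to H^*(E)$ which lifts Borel's map and carries $H^*(BG)$ into the subring $H^*(B)$. It induces an isomorphism
\[ H^*(B)\otimes_{H^*(BG)}H^*(BT)\;\cong\;H^*(E). \]
Moreover, $E$ is rationally fiber homotopy equivalent to the pull-back of $BT_\QQ\to BG_\QQ$ by a map $B\to BG_\QQ$.
\end{thm}

We write $\chi:H^*(BG)\to H^*(B)$ for the restriction of $\varphi$.

\begin{thm}\label{quantum}
Let $B$ be a closed oriented manifold. The isomorphism of theorem \ref{classical} identifies the vertical quantum multiplication on $E$ with the $G$-equivariant quantum multiplication on $X$, extended along $\chi$.
\end{thm}

By \cite{K1,K2}, the vertical quantum cohomology is thus obtained by equating the conservation laws of the Toda lattice with characteristic classes of the fibration. For $G=SU(n)$, let $t^n+\Sigma_1t^{n-1}+\dots+\Sigma_n$ be the numerator of
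\[ t+x_1+\cfrac{q_1}{t+x_2+\cfrac{q_2}{\ddots+\cfrac{q_{n-1}}{t+x_n}}}\ . \]
Then the relations are $\Sigma_j(x,q)=\chi(c_j)$, $j=1,\dots,n$, whether or not the fibration comes from a vector bundle.

\bigskip
\noindent{\bf Corollary} {\it
{\rm (a)} The groups $\pi_*(\Ham)\otimes\QQ$ and $\pi_*(G)\otimes\QQ$ have the same image in the rational homotopy of the space of self-equivalences of $X$.

{\rm (b)} Let $X$ be the manifold of complete flags in $\CC^n$, and let $\Omega$ be the component of $\omega$ in the space of symplectic forms cohomologous to $\omega$. Then
\[ \dim\pi_{2k-1}(\Omega)\otimes\QQ\ \ge\ 2^{\,n-k-1},\qquad 2\le k\le n-1 .\]
This many independent classes become trivial in the space of nondegenerate two-forms.}

\bigskip

Petrie \cite{Pe} asked how far a circle action on a cohomology projective space must resemble a linear one, and Tolman \cite{To} raised the question for Hamiltonian actions. For complete flag manifolds we have the following answer. The positive roots $\alpha\in H^2(BT)$ are chosen to be the Chern roots of $TX$.

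\begin{thm}\label{actions}
Let a compact connected Lie group $K$ act on $X$ preserving $\omega$. Then the total equivariant Chern class of $TX$ is $\prod_{\alpha>0}(1+\varphi(\alpha))$.

If $K$ is a circle, then after passing to a finite cover of $K$ there is a homomorphism $K\to T$ whose action on $X$ has the same equivariant cohomology ring. The fixed components of the two actions are in a bijection which preserves their cohomology rings, their weights and, up to a common constant, their moment values.
\end{thm}

For flags in $\CC^n$, theorem \ref{classical} holds without denominators, even in complex cobordism.

\begin{thm}\label{integral}
Let $G=SU(n)$, let $B$ be a finite complex, and suppose that $H^2(E,\ZZ)\to H^2(X,\ZZ)$ is onto. Then the tautological line bundles extend to line bundles $L_1,\dots,L_n$ on $E$ such that $L_1+\dots+L_n=\pi^*V$ for some $V\in K^0(B)$. In every complex oriented cohomology theory $h$,
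\[ h^*(E)\cong h^*(B)[x_1,\dots,x_n]\big/\bigl(e_1(x)-c_1(V),\dots,e_n(x)-c_n(V)\bigr), \]
where $x_j=c_1(L_j)$ and the $e_j$ are the elementary symmetric polynomials.
\end{thm}

{\em Remarks.} 1) For $S^2$ and $S^2\times S^2$, theorem \ref{classical} follows from the known homotopy type of $\Ham$. In higher dimensions Reznikov \cite{Re}, K\c edra--McDuff \cite{KM} and Gal--K\c edra--Tralle \cite{GKT} showed in many cases that the characteristic classes of $G$ extend to $B\Ham$. These are lower bounds, obtained without holomorphic curves. Theorem \ref{classical} is the corresponding upper bound, and it is false for smooth fibrations.

2) The closest earlier work is Seidel's \cite{Se} on $\CC P^m\times\CC P^n$. He observed that fiberwise Gromov--Witten invariants restrict the cohomology ring of a symplectic fibration over a sphere, and used this to compare symplectomorphisms with diffeomorphisms. Our starting point and the plan of the proof of (b) are his. For further uses of parametrized invariants see \cite{LO,Bu,SW}. What is added here is that the lines make the ideal of relations stable under divided differences, and that this determines the ring over an arbitrary base.

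3) The Weyl group was recovered from $\CC P^1$-fibrations of a Fano manifold in \cite{OSWW}, and Weber--Wi\'sniewski \cite{WW} deduced that complete flag varieties are rigid in Fano families. Theorem \ref{classical} is a symplectic counterpart of their theorem. The uniqueness argument for theorem \ref{quantum} is close in spirit to Mare's \cite{Ma}. The ratio of Euler classes in the proof of theorem \ref{actions} goes back to \cite{Pe}.

4) Theorem \ref{classical} fails for some invariant forms which are not monotone, and for some monotone partial flag manifolds. Examples are given at the end of section \ref{appl}. We do not determine the homotopy type of $\Ham$ itself, and we prove the formula for Chern classes only for compact structure groups.

\section{Lemma}

Holomorphic curves enter the proofs of theorems \ref{classical}, \ref{actions} and \ref{integral} only through the lemma below. Let $\alpha_i$ be the simple roots and $s_i$ the simple reflections. Each $\alpha_i$ defines a holomorphic $\CC P^1$-fibration $X\to X_i$, and we denote the class of its fiber by $d_i$. The $d_i$ form a basis of $H_2(X,\ZZ)$ and pair with $H^2(X)=H^2(BT)$ as the simple coroots. In particular $\omega(d_i)=c_1(d_i)=2$.

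\bigskip
\noindent{\bf Lemma} {\it
Let $\pi:E\to B$ be a Hamiltonian fibration over a closed oriented manifold. For each $i$ there are a $\CC P^1$-bundle $p:U\to M$ over a closed manifold and a map $ev:U\to E$ such that $\pi\circ ev$ factors through $p$, and $ev$ sends each fiber of $p$ to a sphere of class $d_i$. They have the following properties.

{\bf Injectivity}: $ev^*:h^*(E)\to h^*(U)$ is injective for every complex oriented theory $h$.

{\bf Descent}: If a rational or integral class $y\in H^2(E)$ vanishes on $d_i$, then $ev^*y$ is pulled back from $M$.

{\bf Freeness}: If $y\in H^2(E)$ does not vanish on $d_i$, then $1$ and $ev^*y$ form a basis of $H^*(U)$ over $H^*(M)$.}

\bigskip

Three comments prepare its use.

1. Since $\Ham$ is connected, the class $d_i$ makes sense in every fiber. A complex oriented theory is understood to be multiplicative and commutative. Ordinary cohomology, $K$-theory and complex cobordism are examples.

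2. A connected finite complex is a retract, up to homotopy, of a closed oriented manifold, namely the double of a regular neighbourhood in a Euclidean space. A fibration extends to that manifold by pull-back along the retraction. Also, a rational class which vanishes on all finite subcomplexes is zero. So a rational characteristic class of Hamiltonian fibrations is zero if it is zero over all closed oriented manifolds.

3. The homomorphism $\varphi$ can be defined by topology alone. Put
\[ P=H^*(BT),\qquad R=H^*(B), \]
and fix an invariant $Q=\sum c_jy_j^2\in P^W$, where the $y_j$ form a basis of $H^2(BT)$ and all $c_j>0$. In the Serre spectral sequence of $E$ the second differential vanishes, because $X$ has no odd cohomology. Let $\beta_j\in H^3(B)$ be the transgression of $y_j$. As $Q=0$ on $X$, the Leibniz rule gives $\sum 2c_j\beta_j\otimes y_j=0$, so all $\beta_j=0$. Hence the $y_j$ lift to classes $\tilde y_j$ on $E$, and by Leray--Hirsch any lift of a basis of $H^*(X)$ is a basis of $H^*(E)$ over $R$. In particular,
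\[ \sum c_j\tilde y_j^2=\sum 2c_jr_j\tilde y_j+r \]
for unique $r_j\in H^2(B)$ and $r\in H^4(B)$. Define $\varphi(y_j)=\tilde y_j-r_j$. This is the only lift of Borel's map with $\varphi(Q)\in R$, so it is natural in $B$.

\bigskip

We now deduce theorem \ref{classical}. Uniqueness is contained in comment 3. Let $I$ be the kernel of the surjection $R\otimes P\to H^*(E)$ given by $\varphi$, and let
\[ \partial_if=(f-s_if)/\alpha_i \]
be the divided difference, extended $R$-linearly to $R\otimes P$. Suppose first that $B$ is a closed oriented manifold. We claim that
\begin{equation}\label{stable}
\partial_iI\subset I\qquad\mbox{for all } i.
\end{equation}

The ring $P^{s_i}$ is generated by $\alpha_i^2$ and the linear forms vanishing on $d_i$. The coefficient of $\alpha_i^2$ in $Q$ is nonzero, so $\alpha_i^2$ may be replaced by $Q$ in this list. Now $\varphi(Q)\in R$, and $ev^*R$ is pulled back from $M$. Together with descent, this shows that $ev^*\varphi(R\otimes P^{s_i})$ is pulled back from $M$. Write $f\in I$ as $f_0+f_1\alpha_i$ with $f_0,f_1\in R\otimes P^{s_i}$. Then
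\[ 0=ev^*\varphi(f_0)+ev^*\varphi(f_1)\cdot ev^*\varphi(\alpha_i). \]
Since $\alpha_i(d_i)=2$, freeness gives $ev^*\varphi(f_1)=0$, and injectivity gives $f_1\in I$. As $\partial_if=2f_1$, this proves (\ref{stable}).

By \cite{BGG} there is a homogeneous basis $\Sch_w$, $w\in W$, of $P$ over $P^W$ with $\Sch_e=1$, such that $\partial_i\Sch_w=\Sch_{ws_i}$ if $ws_i<w$, and $\partial_i\Sch_w=0$ otherwise. The classes $\varphi(\Sch_w)$ form a basis of $H^*(E)$ over $R$. Given $f\in P^W$, there are therefore unique $r_w\in R$ with $f-\sum r_w\Sch_w\in I$. Applying (\ref{stable}) we get
\[ \sum_{w:\ ws_i<w}r_w\Sch_{ws_i}\in I, \]
so $r_w=0$ whenever $ws_i<w$. Each $w\ne e$ has such an $i$. Thus $\varphi(f)=r_e\in R$. The $r_w$ are characteristic classes, so by comment 2 the same conclusion holds over any base. The resulting map $R\otimes_{P^W}P\to H^*(E)$ takes a basis to a basis, and is an isomorphism.

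Finally, $BT_\QQ$ and $BG_\QQ$ are products of Eilenberg--MacLane spaces. Hence $\varphi$ and $\chi$ are induced by maps $E\to BT_\QQ$ and $B\to BG_\QQ$, and the two composites $E\to BG_\QQ$ are homotopic. A homotopy gives a map over $B$ from $E$ to the homotopy pull-back of $BT_\QQ$. On a fiber it is a map $X\to X_\QQ$ inducing the identity on $H^2$, hence a rational equivalence. Theorem \ref{classical} is proved.

\bigskip

The lemma is proved in \ref{spheres} and \ref{eval}, and theorem \ref{quantum} in \ref{vertical}. The remaining statements are proved in section \ref{appl}.

\section{Spheres and quantum multiplication}

\subsection{Spheres of least area}\label{spheres}

Let $B$ be a closed oriented manifold. We may take the fibration to be smooth. Trivialize it symplectically near a closed ball $D\subset B$. Consider smooth families $J=(J_b)$ of $\omega$-compatible almost complex structures on the fibers, with $J_b$ equal to the standard structure for $b\in D$. Let $\widetilde M$ be the space of pairs $(b,f)$, where $f:\CC P^1\to E_b$ is $J_b$-holomorphic of class $d_i$.

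The form $\omega$ takes values in $2\ZZ$ on $H_2(X,\ZZ)$, so $\omega(d_i)=2$ is the least possible area of a nonconstant holomorphic sphere. This is where monotonicity is used, and it has two consequences.

First, no such $f$ is multiply covered. The transversality theorem for simple curves \cite[Chapter 3]{MS}, with $b$ as a parameter, shows that $\widetilde M$ is cut out transversally over $B\setminus D$ for generic $J$. Over $D$ every sphere is already regular, because $TX$ is globally generated. So $\widetilde M$ is a manifold of dimension
\[ \dim B+\dim_{\mathbb R}X+2c_1(d_i)=\dim E+4, \]
on which $PSL_2(\CC)$ acts freely and properly.

Second, a sequence of such spheres cannot converge to a stable map with two nonconstant components. By Gromov compactness \cite[Chapter 5]{MS}, the manifold $M=\widetilde M/PSL_2(\CC)$ is closed. Put
\[ U=\widetilde M\times_{PSL_2(\CC)}\CC P^1,\qquad ev[b,f,z]=f(z), \]
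and let $p:U\to M$ be the projection. Then $\dim U=\dim E$.

\subsection{The evaluation map}\label{eval}

Descent follows from the exact sequence
\[ 0\to H^2(M)\to H^2(U)\to H^0(M)\otimes H^2(\CC P^1), \]
which holds with rational or integral coefficients. Freeness is the Leray--Hirsch theorem for $p$.

For injectivity we use the usual stable complex structure on spaces of holomorphic curves (see e.g. \cite{AMS}). Up to complex vector bundles, $TU$ is stably the sum of $TB$ and the index bundle of the linearized Cauchy--Riemann operators. The straight line homotopy from these operators to their complex linear parts makes the index bundle complex. On the other hand, $TE$ is the sum of $TB$ and a complex bundle. Hence $ev$ is complex oriented. It has a Gysin map $ev_!:h^*(U)\to h^*(E)$ of degree zero, and
\[ ev_!\,ev^*a=a\cdot ev_!(1). \]

For the standard complex structure, the spheres of class $d_i$ are exactly the fibers of $X\to X_i$. So $ev$ is a diffeomorphism over the interior of $\pi^{-1}(D)$, and $ev_!(1)$ restricts to $\pm1$ at a point of $E$. Since $E$ is a connected finite complex, the kernel of restriction to a point is nilpotent. Thus $ev_!(1)$ is invertible and $ev^*$ is injective. The lemma is proved.

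\subsection{The vertical quantum multiplication}\label{vertical}

Let $\Lambda$ be the ring spanned over $\QQ$ by the symbols $q^d$, $d\in H_2(X,\ZZ)$, with $d=0$ or $c_1(d)>0$, and put $\deg q^d=2c_1(d)$. All these $d$ must be allowed at the outset, since a class which is not effective for the standard structure may be represented by a $J_b$-holomorphic sphere.

Put $A=H^*(E)$. The vertical quantum multiplication $*$ on $A\otimes\Lambda$ is defined by counting spheres in the fibers \cite{AS,Lu,LO}. We use only its standard properties:

(i) It is graded, graded commutative, associative and $R\otimes\Lambda$-bilinear, with unit $1$.

(ii) (Divisor axiom.) There are $R$-linear operators $T_d$ on $A$, almost all zero, such that
\[ x*a=xa+\sum_{d\ne0}x(d)\,q^d\,T_d(a)\qquad\mbox{for } x\in H^2(E),\ a\in A. \]

(iii) It restricts to the usual quantum multiplication on a fiber.

By theorem \ref{classical}, the $G$-equivariant quantum multiplication of \cite{K1} extends along $\chi$ to a second multiplication on $A\otimes\Lambda$ with the same properties. Call its operators $T'_d$. To prove theorem \ref{quantum} we show that (i)--(iii) leave no freedom.

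Suppose that $\Delta=T_d-T'_d$ is nonzero, and take such a $d$ with $c_1(d)$ least. For $x,y\in H^2(E)$, the coefficient of $q^d$ in $x*(y*a)=y*(x*a)$ reads
\[ y(d)[x,T_d]-x(d)[y,T_d]+\sum_{d'+d''=d}x(d')\,y(d'')\,[T_{d'},T_{d''}]=0. \]
Here $x$ and $y$ act by cup product, and $c_1(d'),c_1(d'')>0$. By the choice of $d$, the last sum is the same for both multiplications. Therefore
\[ y(d)[x,\Delta]=x(d)[y,\Delta]. \]
Fix $x=\varphi(\lambda)$ with $\lambda(d)\ne0$. Then $\Delta$ commutes with every $y$ such that $y(d)=0$. So $\Delta$ is linear over the subring $A_d$ generated by $R$ and these $y$.

Express $Q$ through $\lambda$ and linear forms vanishing on $d$. The coefficient of $\lambda^2$ is $Q(d)/\lambda(d)^2>0$. Since $\varphi(Q)\in R$, we get $x^2\in A_d+A_dx$, and hence $A=A_d+A_dx$.

It remains to evaluate $\Delta$ on $1$ and $x$. We have $\Delta(1)=0$ because $1$ is the unit. The class $\Delta(x)$ has degree $4-2c_1(d)\le0$. If the degree is negative it vanishes. If the degree is zero it is determined by its restriction to a fiber, and vanishes by (iii). Thus $\Delta=0$, a contradiction.

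So the two multiplications by classes of degree two agree. By induction on the degree, iterated quantum products of such classes span $A\otimes\Lambda$ over $R\otimes\Lambda$. By associativity the two multiplications coincide, which is theorem \ref{quantum}.

\section{Applications}\label{appl}

{\bf A proof of the corollary}:

(a) Let $\mathrm{aut}$ denote the identity component of the monoid of self-equivalences. By theorem \ref{classical} for the universal fibration, the map $B\Ham\to B\mathrm{aut}(X_\QQ)$ factors through the map $BG_\QQ\to B\mathrm{aut}(X_\QQ)$ which classifies $BT_\QQ\to BG_\QQ$. Since $\pi_*(\mathrm{aut}\,X_\QQ)=\pi_*(\mathrm{aut}\,X)\otimes\QQ$ \cite{HMR}, the image of $\Ham$ lies in the image of $G$. The other inclusion holds because $G$ acts through $\Ham$.

(b) Let $x_1,\dots,x_n$ be the Chern classes of the tautological line bundles. An element of $\pi_{2k-1}(\Diff_0X)$ defines a smooth bundle over $S^{2k}$. As $k\ge2$, the $x_m$ extend uniquely to its total space, and there
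\[ \prod_{m=1}^n(t+x_m)=t^n+u\,\delta(t),\qquad \delta(t)\in H^*(X)[t], \]
where $u$ generates $H^{2k}(S^{2k})$. Pulling back by the pinch map $S^{2k}\to S^{2k}\vee S^{2k}$ shows that $\delta$ is a homomorphism on $\pi_{2k-1}(\Diff_0X)$. By theorem \ref{classical}, it maps $\pi_{2k-1}(\Ham)$ into $\QQ\,t^{n-k}$.

For $1\le j\le n-k$, let $Y_j$ be the manifold of flags $\CC^1\subset\dots\subset\CC^j\subset\CC^n$, and let $\mathcal Q$ be its quotient bundle, of rank $r=n-j$. Then $X$ is the flag bundle of $\mathcal Q$. The space $BU(r)$ is rationally a product of Eilenberg--MacLane spaces, so Chern classes identify
\[ \pi_{2k}\bigl(\mathrm{Map}(Y_j,BU(r)),\mathcal Q\bigr)\otimes\QQ=\bigoplus_{m\le r}H^{2m-2k}(Y_j), \]
see \cite[\S2]{AB}. Thus, given $g\in H^{2r-2k}(Y_j)$, and after multiplying $g$ by a positive integer, we can find a rank $r$ bundle on $S^{2k}\times Y_j$ which extends $\mathcal Q$ and has total Chern class $c(\mathcal Q)+ug$. Its flag bundle $E_g$ is a smooth $X$-bundle over $S^{2k}$ with
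\[ \delta(t)=g\cdot(t+x_1)\cdots(t+x_j). \]

For different $j$ these polynomials have different degrees in $t$. They all vanish at $t=-x_1$, whereas $x_1^{n-k}\ne0$. So they span a space which meets $\QQ\,t^{n-k}$ trivially and has dimension
\[ \sum_{j=1}^{n-k}\dim H^{2(n-j-k)}(Y_j)=\sum_{j=1}^{n-k}\binom{n-k-1}{j-1}=2^{\,n-k-1}. \]
We used that the generators $x_1,\dots,x_j$ of $H^*(Y_j)$ satisfy no relation of polynomial degree $\le n-j$.

By Moser's theorem $\Diff_0X\to\Omega$ is a fibration, and the identity component of its fiber is $\Ham$. So the cokernel of $\pi_{2k-1}(\Ham)\to\pi_{2k-1}(\Diff_0X)$ embeds in $\pi_{2k-1}(\Omega)$, and the inequality follows. The vertical tangent bundle of $E_g$ is an extension of $TY_j$ by the relative tangent bundle of a flag bundle. It therefore has a complex structure extending the standard one on a fiber. This says that the corresponding class is trivial in the space of almost complex structures, which is homotopy equivalent to the space of nondegenerate two-forms.

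\bigskip

{\bf A proof of theorem \ref{actions}}:

The action is Hamiltonian, since $X$ is simply connected. The ring $H^*_K(X)$ is free over $H^*(BK)$, so a class in it is zero if it vanishes on every circle in $K$. As $\varphi$ is natural, we may assume that $K$ is a circle. Write $H^*(BK)=\QQ[u]$.

\medskip

{\em Step 1. The linear model.} Restricting $\varphi$ to a fixed point gives a linear map $H^2(BT)\to H^2(BK)$. After we replace $K$ by a finite cover, this map is induced by a homomorphism $K\to T$. Let $X'$ be $G/T$ with the resulting linear action, and mark its data by primes. The two actions have the same $\chi$. So theorem \ref{classical} gives an isomorphism of $\QQ[u]$-algebras
\[ H^*_K(X')\cong H^*_K(X),\qquad \varphi'(\lambda)\mapsto\varphi(\lambda). \]

Invert $u$ and apply the localization theorem. Comparing idempotents, we obtain a bijection $F'\leftrightarrow F$ of fixed components and isomorphisms $H^*(F')[u^{\pm1}]\cong H^*(F)[u^{\pm1}]$. On $F$, the class $\varphi(\lambda)$ is the sum of a multiple of $u$ and the nilpotent class $\lambda|_F$. This decomposition is unique, so both parts are matched. The classes $\lambda|_F$ generate $H^*(F)$, and we may thus identify $H^*(F')=H^*(F)$.

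For each integral weight $\lambda$, the line bundle with Chern class $\lambda$ admits a lift of the action \cite{HY}. Adjusting the lift at the chosen fixed point, we get an equivariant line bundle $L_\lambda$ with equivariant Chern class $\varphi(\lambda)$. Let $t$ be the basic character of $K$, and put
\[ \mathcal H=\bigoplus_FH^*(F,\CC)[t^{\pm1}]. \]
Let $\mathcal K,\mathcal K'\subset\mathcal H$ be the images of the complexified equivariant $K$-rings of $X$ and $X'$ under restriction to the fixed set and the Chern character. By \cite{KK}, $\mathcal K'$ is generated over $\CC[t^{\pm1}]$ by the $L'_\lambda$. These have the same images as the $L_\lambda$. Therefore
\[ \mathcal K'\subset\mathcal K. \]

\medskip

{\em Step 2. Euler classes.} Let $N_F=\bigoplus_mN_{F,m}$ be the weight decomposition of the normal bundle, and let $\sigma(F)$ be the sum of its weights. Because $[\omega]=c_1(X)$, the moment map can be normalized so that $\mu(F)=-\sigma(F)$. It is a Morse--Bott function whose negative bundle is $\bigoplus_{m<0}N_{F,m}$. The equivariant first Chern class of $TX$ differs from $\varphi(\sum_{\alpha>0}\alpha)$ by a multiple of $u$. Hence $\sigma(F)=\sigma'(F)+c$ with $c$ independent of $F$, and $\mu$ and $\mu'$ order the components in the same way.

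Put
\[ e^\pm_F=\prod_{\pm m>0}\ \prod_{y}(1-t^{-m}e^{-y}), \]
where $y$ runs over the Chern roots of $N_{F,m}$. These are not zero divisors. So the long exact sequences of the filtration by $\mu$ break into short ones, and the equivariant $K$-ring of each sublevel set injects into that of its fixed set \cite{AB,HL}. Consequently the elements of $\mathcal K$ which vanish on all components below $F$ restrict on $F$ to exactly the multiples of $e^-_F$. The same is true for $\mathcal K'$, and for $-\mu$ with $e^+_F$. From $\mathcal K'\subset\mathcal K$ we conclude that
\[ \psi^\pm_F:=e'^{\,\pm}_F/e^\pm_F\ \in\ H^*(F,\CC)[t^{\pm1}]. \]

Denote by a bar the component in $H^0(F,\CC)[t^{\pm1}]=\CC[t^{\pm1}]$. The {\em width} of a Laurent polynomial is its top degree minus its bottom degree. Then
\[ \mathrm{width}\,\bar\psi^+_F-\mathrm{width}\,\bar\psi^-_F=\sigma'(F)-\sigma(F)=-c. \]
At the minimum of $\mu$ we have $\psi^-_F=1$, and at the maximum $\psi^+_F=1$. Hence $c=0$, and
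\begin{equation}\label{width}
\mathrm{width}\,\bar\psi^+_F=\mathrm{width}\,\bar\psi^-_F\qquad\mbox{for all } F.
\end{equation}

\medskip

{\em Step 3. The weights.} By the fixed point formula \cite{ASe}, the equivariant index of $a\in\mathcal K$ is
\[ \mathrm{ind}(a)=\sum_F\int_F\frac{a_F\,\mathrm{Td}(F)}{e^+_Fe^-_F}\ \in\ \CC[t^{\pm1}]. \]
The functional $\int_F$ is a nonzero multiple $\kappa_F$ of $\int_{F'}$. So $\mathrm{ind}(a)=\mathrm{ind}'(a\psi)$, where $\psi\in\mathcal H$ has components
\[ \psi_F=\kappa_F\,\frac{\mathrm{Td}(F)}{\mathrm{Td}(F')}\,\psi^+_F\psi^-_F. \]
The pairing $\mathrm{ind}'(ab)$ is perfect on $\mathcal K'$ over $\CC[t^{\pm1}]$, since its matrix between the structure sheaves of the Schubert varieties and of the opposite Schubert varieties is unitriangular. Moreover $\mathcal K'$ and $\mathcal H$ become equal over $\CC(t)$. Since $\mathrm{ind}$ takes Laurent polynomial values on $\mathcal K'$, it follows that $\psi\in\mathcal K'$.

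Suppose that the widths in (\ref{width}) are positive for some $F$, and take such an $F$ with $\mu(F)$ least. Then $\bar\psi^-_F$ has a root $\zeta\in\CC^*$. It is also a root of $\bar e'^{\,-}_F$, so $\zeta^m=1$ for some negative weight $m$ of the linear action at $F'$. This weight belongs to a $T$-invariant sphere in $X'$, which joins $F'$ to a lower component $F'_1$ and is fixed pointwise by $\zeta\in K$. Therefore $\zeta$ acts on each $L'_\lambda$ by the same scalar at both poles, and
\[ \bar a_{F_1}(\zeta)=\bar a_F(\zeta)\qquad\mbox{for all } a\in\mathcal K'. \]
Taking $a=\psi$ gives $\bar\psi_{F_1}(\zeta)=0$. So the widths are positive at $F_1$, against the choice of $F$.

Thus every $\bar\psi^\pm_F$ is a monomial. A product of factors $1-t^{m}$ with $m>0$ determines its exponents, so the two actions have the same weights at each $F$.

\medskip

{\em Step 4. Chern classes.} Since the weights agree, $\psi^+_F$ is a product of ratios $(1-t^{-m}e^{-y'})/(1-t^{-m}e^{-y})$ with $m>0$. It has a finite limit at $t=0$ and the limit $1$ at $t=\infty$. Being a Laurent polynomial, it equals $1$. Now
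\[ \log e^+_F=-\sum_{m>0}\sum_{k>0}\frac{t^{-mk}}{k}\sum_ye^{-ky}, \]
so induction on $m$ gives $\mathrm{ch}\,N_{F,m}=\mathrm{ch}\,N'_{F,m}$ for all $m>0$. Negative $m$ are treated in the same way. Forgetting the action, $\mathrm{ch}\,TX=\sum_{\alpha>0}e^\alpha$ on both $X$ and $X'$, so $\mathrm{ch}\,TF=\mathrm{ch}\,TF'$ as well.

Hence the equivariant Chern classes of $X$ and $X'$ agree on the fixed set. Restriction to the fixed set is injective, so they agree. For $X'$ the total class is $\prod_{\alpha>0}(1+\varphi'(\alpha))$, and the theorem follows.

\bigskip

{\bf A proof of theorem \ref{integral}}:

By the retraction in comment 2, we may assume that $B$ is a closed oriented manifold. Choose integral lifts $y_j$ of the Chern classes of the tautological line bundles. By Leray--Hirsch, $e_1(y)$ comes from $B$, and $e_2(y)=\sum r_jy_j+r$ with $r_j,r\in H^*(B,\ZZ)$. Replacing $y_j$ by $y_j+r_j$, we arrange that both $e_1(y)$ and $e_2(y)$ come from $B$. Let $L_j$ be the line bundle with Chern class $y_j$.

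Fix $i$, and pull everything back to the manifold $U$ of the lemma. For $j\ne i,i+1$ the class $y_j$, and hence the bundle $L_j$, comes from $M$ by descent. Using $e_1(y)$ and $e_2(y)$, we see that $y_i+y_{i+1}$ and $y_iy_{i+1}$ come from $M$ too.

The bundle $L_i$ has degree $-1$ on the fibers of $p$. So $U$ is the projectivization of a rank two bundle $\mathcal F$ on $M$, with tautological subbundle $L_i$. Compare the two relations
\[ y_i^2-c_1(\mathcal F)\,y_i+c_2(\mathcal F)=0,\qquad y_i^2-(y_i+y_{i+1})\,y_i+y_iy_{i+1}=0. \]
Since $1,y_i$ is a basis over $H^*(M,\ZZ)$, we get $c_1(\mathcal F)=y_i+y_{i+1}$. Thus $p^*\mathcal F\cong L_i\oplus L_{i+1}$.

Now let $x_j=c_1(L_j)\in h^2(E)$. We have shown that a polynomial in $h^*(B)[x_1,\dots,x_n]$ which is symmetric in $x_i,x_{i+1}$ becomes, on $U$, a class from $M$. By the projective bundle theorem, $1,x_i$ is a basis of $h^*(U)$ over $h^*(M)$. Any polynomial can be written as $f=f_0+f_1x_i$ with $f_0,f_1$ symmetric in $x_i,x_{i+1}$. If $f$ vanishes in $h^*(E)$, then $f_1$ vanishes on $U$, and hence on $E$ by injectivity. So the ideal of relations is stable under $f\mapsto(f-s_if)/(x_i-x_{i+1})$.

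The Schubert polynomials have integer coefficients, and by Leray--Hirsch they form a basis of $h^*(E)$ over $h^*(B)$. The argument after (\ref{stable}) now shows that every $e_j(x)$ lies in $h^*(B)$. For $K$-theory and $j=1$ this says that $\sum L_j=\pi^*V$. It follows that $e_j(x)=c_j(V)$ in every theory $h$. The quotient ring in the theorem is spanned by the Schubert polynomials, so it maps isomorphically onto $h^*(E)$.

\bigskip

{\bf Two examples}:

1. Let $n\ge3$, and let $E_g$ be one of the bundles in the proof of (b), with $g\ne0$. A unitary connection on the rank $r$ bundle gives a closed two-form $\eta$ on $E_g$ which is K\"ahler on the fibers of $E_g\to S^{2k}\times Y_j$. Choose the connection to be the standard one over the base point of $S^{2k}$. For small $\epsilon>0$, the form $\omega_{Y_j}+\epsilon\eta$ is symplectic on each fiber of $E_g\to S^{2k}$, and it is $G$-invariant on the fiber over the base point. So $E_g$ is a Hamiltonian fibration for an invariant form, and it violates the conclusion of theorem \ref{classical}.

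2. The manifold of flags $\CC^1\subset\CC^2\subset\CC^4$ is the projectivization of the quotient bundle on $\CC P^3$. That bundle is an extension of $\mathcal O(1)$ by the null-correlation bundle $\mathcal N$. Scaling the extension class degenerates the flag manifold to $X_0=\mathbb P(\mathcal N\oplus\mathcal O(1))$, see \cite{Li}. Let $z$ be the hyperplane class and $\xi$ the Chern class of the dual tautological bundle. Then $c_1(X_0)=3(\xi+z)+2z$ is ample, because $\mathcal N(1)$ is globally generated. By Moser's theorem, $X_0$ with a K\"ahler form in the class $c_1$ is symplectomorphic to the monotone flag manifold.

The circle which scales $\mathcal O(1)$ thus gives a Hamiltonian fibration over $S^2$. Its cohomology ring is
\[ \QQ[u,z,\xi]\big/\bigl(u^2,\ z^4,\ (\xi^2+z^2)(\xi+z+u)\bigr). \]
The analogue of theorem \ref{classical} would make this the ring of a product, since $H^2(BSU(4))=0$. Some lifts $z+au$ and $\xi+bu$ would then satisfy the relations of the fiber. The quartic relation forces $a=0$. The cubic one then requires
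\[ \xi^2+z^2=b\,(3\xi^2+2\xi z+z^2), \]
which is impossible.

\end{document}
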